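\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lt}[1]{\left\|#1\right\|_{L^2}}

\title{The Degree of a Lipschitz Map to a High-Dimensional Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Background and Statement of the Main Results}

How large can the degree of an $L$-Lipschitz self-map of the unit round sphere $S^n$ be? This problem goes back to Olivier \cite{Ol}, and it was taken up by Roitberg \cite{Ro} and Gromov \cite{G1}, \cite[Chapter 2]{G2}. Write $D_n(L)$ for the largest such degree. Comparing volumes gives
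$$D_n(L)\le L^n.$$
Gromov showed that this bound has the right order of growth in $L$. He also showed that only a flat manifold can have self-maps of large degree that attain it asymptotically \cite[2.32]{G2}. Thus the constant
$$c_n=\limsup_{L\to\infty}D_n(L)/L^n$$
satisfies $0<c_n<1$ for $n\ge2$.

These two inequalities leave a gap that is exponential in the dimension. Constructions by packing give only $c_n\ge C^{-n}$, and the flatness theorem gives no quantitative upper bound. To our knowledge it was not known whether $c_n$ tends to $0$. We show that the decay is exponential. The same loss occurs for every $L\ge2$, and not only in the limit.

\begin{thm}\label{main}
There is an absolute constant $\theta<1$ such that
$$\Bigl(\frac{L}{2\pi}\Bigr)^n\le D_n(L)\le(\theta L)^n$$
for all $n\ge2$ and all $L\ge2$. In particular, $(2\pi)^{-n}\le c_n\le\theta^n$.
\end{thm}

The new assertion is the upper bound. The lower bound is the classical packing construction, recalled in \S\ref{sectlower}.

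For large $L$ the loss does not depend on the source. If $M$ is a closed oriented Riemannian $n$-manifold, let $D(M,L)$ be the largest degree of an $L$-Lipschitz map $M\to S^n$.

\begin{thm}\label{general}
With the same $\theta$, for every such $M$ of dimension $n\ge 2$,
$$\limsup_{L\to\infty}\frac{D(M,L)}{L^n}\le\theta^n\,\frac{\Vol(M)}{\Vol(S^n)}.$$
\end{thm}

Olivier and Roitberg worked with the \emph{dilatation} $\delta(n,k)$, the infimum of the Lipschitz constants of self-maps of $S^n$ of degree $k$. It is classical that $\delta(n,k)\ge2$ when $|k|\ge2$; see \cite[Chapter 2]{G2}. Theorem~\ref{main} therefore improves the volume bound $\delta(n,k)\ge|k|^{1/n}$ by a factor independent of both $n$ and $k$.

\begin{cor}\label{dil}
For all $n\ge2$ and $|k|\ge2$ we have $\delta(n,k)\ge\theta^{-1}|k|^{1/n}$.
\end{cor}

The proof compares two effects of smoothing a $1$-Lipschitz map by a Gaussian of small total variance $\beta$. If the map takes values in the unit sphere, the smoothed map lies within $O(\beta)$ of the sphere, and projecting it back multiplies Jacobians by at most $e^{O(\beta n)}$. On the other hand, we prove that smoothing brings the average Jacobian below $e^{-C\beta n}$, with $C$ large enough to outweigh that factor. The second statement follows from Proposition~\ref{key}, which is the main step. We deduce the theorems from it in \S\ref{sectdegree} and prove it in \S\S\ref{sectstat}--\ref{sectkey}.

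\subsection{Remarks on the Constants}

Both restrictions in Theorem~\ref{main} have a reason. The maps $z\mapsto z^k$ attain the volume bound on the circle, and the identity attains it when $L=1$. The number $2$ could be replaced by any number greater than $1$, at the cost of changing $\theta$.

We do not find the best $\theta$, and the argument as written gives no numerical value for it. The join of $r$ copies of $z\mapsto z^2$ is a $2$-Lipschitz self-map of $S^{2r-1}$ of degree $2^r$, so $\theta\ge1/\sqrt2$. More generally, joins show that $D_{p+q+1}(L)\ge D_p(L)D_q(L)$. Hence $\lim_{n\to\infty}D_n(L)^{1/n}$ exists for each $L\ge2$, and the theorem places it between $L/2\pi$ and $\theta L$.

\subsection{Comparison with Other Approaches}

Peng and Tang \cite{PT} studied individual values of the dilatation and showed that $\delta(2,4)<3$ and $\delta(3,4)=2$. In a fixed dimension, strictness of the volume bound is a consequence of the rigidity theorem of Liouville and Reshetnyak; see \cite{KMS} for its Riemannian form and \cite{FJM} for a quantitative Euclidean form. We use this rigidity for the finitely many small values of $n$.

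That argument does not address large $n$. A map whose mean Jacobian is $e^{-\varepsilon n}$ need be nearly isometric only on a set of exponentially small measure. It may also reverse orientation on almost half of that set.

Closest in method is the work of Berdnikov, Guth and Manin \cite{BGM}. They compare many scales, by Littlewood--Paley theory, to improve the volume bound by a power of $\log L$ for certain fixed targets. Their obstruction comes from the real cohomology ring of the target, and it vanishes for spheres.

We borrow several analytic ideas. Hyt\"onen and Naor \cite{HN} used the heat flow to study Lipschitz maps with good control of the dimension. The proof of Lemma~\ref{entropy} is the heat flow argument relating transport to entropy, as in Otto and Villani \cite{OV}. Lemma~\ref{korn} combines the identity behind Korn's inequality (see \cite{CDHMM} for a Gaussian version) with a commutator estimate of the kind used in \cite{CET,CDS}.

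\section{Gaussian Smoothing and the Nearly Isometric Set}

\subsection{Norms and Smoothing Operators}

Throughout, $N=n+1$. We write $B_R$ for the ball of radius $R$ about $0$ in $\R^N$, and $\omega_N=\Vol(B_1)$. Let $Z$ be a centered Gaussian vector in $\R^N$ with covariance $I/N$, so that $\E|Z|^2=1$. For a bounded measurable map $u$ from $\R^N$ to a Euclidean space $V$, put
$$P_tu(x)=\E\,u(x+\sqrt t\,Z).$$
The standard facts (G1)--(G7) about these operators are collected in \S\ref{sectgauss}.

We always give $\operatorname{Hom}(\R^N,V)$ the normalized Euclidean norm
$$\|T\|^2=\frac1N\sum_{i=1}^N\|Te_i\|^2.$$
Starting from the usual norm $|\cdot|$ on $V=\R^N$, this gives $\|A\|^2=\tr(A^{\top}A)/N$ for an $N\times N$ matrix. Applied once more, it gives $\|H\|^2=N^{-2}\sum H_{ijk}^2$ for an array with three indices. A \emph{contraction} is a matrix of operator norm at most $1$. A contraction has $\|A\|\le1$, with equality exactly when it is orthogonal.

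\begin{defn}
A map $f\colon\R^N\to\R^N$ is \emph{admissible} if it is $1$-Lipschitz and $|f|\le1$. For such a map and $t>0$ we set
$$f_t=P_tf,\qquad A_t=\nabla f_t,\qquad H_t=\nabla^2f_t.$$
\end{defn}

Each $A_t(x)$ is a contraction. We have $P_sA_t=A_{s+t}$ and $P_sH_t=H_{s+t}$. Applying (G4) to $f$, and then to $A_{t/2}$, shows that
\begin{equation}\label{lip}
A_t\text{ is }t^{-1/2}\text{-Lipschitz},\qquad H_t\text{ is }(2/t)\text{-Lipschitz}.
\end{equation}

\subsection{The Volume of the Nearly Isometric Set}

For admissible $f$ and $\beta>0$ let
$$E_\beta(f)=\{x\in\R^N:\ \|A_\beta(x)\|^2\ge1-9\beta\}.$$

\begin{prop}\label{key}
There are absolute constants $\beta\in(0,1/16]$ and $N_0$ with the following property. If $N\ge N_0$, $f\colon\R^N\to\R^N$ is admissible, and $R\ge\beta^{-1/2}$, then
$$\Vol\bigl(E_\beta(f)\cap B_R\bigr)\le e^{-4\beta N}\Vol(B_R).$$
\end{prop}

\begin{rem}\label{examples}
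Smoothing is essential here: folding each coordinate into $[-N^{-1/2},N^{-1/2}]$ gives an admissible map whose differential is orthogonal almost everywhere. The dimension of the target is also essential. The map $x\mapsto N^{-1/2}(e^{i\sqrt N x_k})_{k=1}^N$ into $\R^{2N}$ is $1$-Lipschitz, has norm $1$, and has $\|A_\beta\|^2=e^{-\beta}$ everywhere.
\end{rem}

\subsection{The Jacobian after Smoothing}

From here to the end of \S\ref{sectdegree} we assume Proposition~\ref{key}, and $\beta$ denotes the constant it provides. For admissible $f$ define
$$J(x)=\sqrt e\;e^{2\beta n}\,\|A_\beta(x)\|^n.$$

\begin{lem}\label{jac}
\begin{enumerate}
\item[(a)] Suppose $P_\beta|f|^2(x)\ge1-2\beta$. Then $g=f_\beta/|f_\beta|$ is defined near $x$, and its Jacobian at $x$ along any hyperplane has absolute value at most $J(x)$.
\item[(b)] If $N\ge N_0$ and $R\ge\beta^{-1/2}$, then $\int_{B_R}J\le4e^{-2\beta n}\Vol(B_R)$.
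\end{enumerate}
\end{lem}

\begin{proof}
By (G3), $|f_\beta(x)|^2\ge1-3\beta\ge e^{-4\beta}$. The differential of $g$ is $A_\beta/|f_\beta|$ followed by an orthogonal projection. By the inequality of arithmetic and geometric means, its Jacobian along a hyperplane is at most
$$|f_\beta|^{-n}\Bigl(\frac Nn\|A_\beta\|^2\Bigr)^{n/2}\le J.$$
For (b), we have $\|A_\beta\|^n\le1$ on $E_\beta(f)$, and $\|A_\beta\|^n\le e^{-4\beta n}$ off this set. By Proposition~\ref{key}, the mean of $\|A_\beta\|^n$ over $B_R$ is at most $2e^{-4\beta n}$. Finally, $2\sqrt e<4$.
\end{proof}

\section{The Bounds on the Degree}\label{sectdegree}

Fix $n_0\ge\max(N_0,2)$ such that $8(n+1)\le e^{\beta n}$ for all $n\ge n_0$.

\subsection{Self-Maps in Large Dimensions}

\begin{prop}\label{large}
Let $j$ be a positive integer with $2^j\ge\beta^{-1/2}$. If $n\ge n_0$ and $L\ge2$, then $D_n(L)\le e^{-\beta n/j}L^n$.
\end{prop}

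\begin{proof}
Let $\varphi\colon S^n\to S^n$ be $L$-Lipschitz of degree $k$. Suppose first that $L\ge\beta^{-1/2}$. Define
$$f(x)=\min(1,|x|/L)\,\varphi(x/|x|),\qquad f(0)=0.$$
The differential of $f$ sends the radial line and its orthogonal complement to orthogonal subspaces, and it has operator norm at most $1$ on each. So $f$ is admissible.

Let $|x|\ge L$ and $\xi=x/|x|$. Since $|x+v|\ge L-|\langle v,\xi\rangle|$, we have $|f(x+v)|^2\ge1-2|\langle v,\xi\rangle|/L$. Therefore
$$P_\beta|f|^2(x)\ge1-2\sqrt\beta/L\ge1-2\beta,$$
and Lemma~\ref{jac}(a) applies at $x$. Moreover $|f_\beta-f|\le\sqrt\beta<1$. Hence on every sphere $|x|=\rho$ with $\rho\ge L$ the map $g$ is homotopic to $f$, and has degree $k$. It follows that
$$|k|\,N\omega_N=|k|\Vol(S^n)\le\int_{|x|=\rho}J.$$

Integrate over $L\le\rho\le R$, where $R=2^{1/N}L$. As $R-L\ge(L\log2)/N$, Lemma~\ref{jac}(b) gives
$$|k|\,\omega_NL\log2\le4e^{-2\beta n}\cdot2\omega_NL^N.$$
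Thus $|k|\le12e^{-2\beta n}L^n\le e^{-\beta n}L^n$.

For arbitrary $L\ge2$, apply this to the $j$-th iterate of $\varphi$, which is $L^j$-Lipschitz and has degree $k^j$.
\end{proof}

\subsection{Maps from Euclidean Balls}

Let $B^n_\rho$ be the closed ball of radius $\rho$ in $\R^n$, and let $\sigma$ be the volume form of $S^n$. Put
$$\mu_n(\rho)=\sup_u\frac{1}{\Vol(B^n_\rho)}\int_{B^n_\rho}u^*\sigma,$$
where $u$ runs over the $1$-Lipschitz maps $B^n_\rho\to S^n$.

\begin{claim}\label{blowup}
For every closed oriented Riemannian $n$-manifold $M$ and every $\rho>0$,
$$\limsup_{L\to\infty}\frac{D(M,L)}{L^n}\le\mu_n(\rho)\,\frac{\Vol(M)}{\Vol(S^n)}.$$
\end{claim}

\begin{proof}
Multiply distances in $M$ by $L$. An $L$-Lipschitz map of degree $k$ becomes a $1$-Lipschitz map with mean Jacobian $\kappa=k\Vol(S^n)/(L^n\Vol(M))$. As $L\to\infty$, the exponential maps identify all balls of radius $\rho$ with $B^n_\rho$, with distortion $1+o(1)$ uniformly in the center.

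The Jacobian is bounded by $1$, so by Fubini's theorem its mean on one of these balls is at least $\kappa-o(1)$. Precomposing with the exponential map and with a dilation of ratio $1-o(1)$ shows that $\mu_n(\rho)\ge\kappa-o(1)$.
\end{proof}

\begin{prop}\label{flat}
If $n\ge n_0$, then $\limsup_{\rho\to\infty}\mu_n(\rho)\le e^{-\beta n}$.
\end{prop}

\begin{proof}
Let $\rho\ge\beta^{-1/2}$ and let $u\colon B^n_\rho\to S^n$ be $1$-Lipschitz. Extend $u$ to $\R^n$ using the nearest point projection onto the ball. Put $f(x,y)=u(x)$ on $\R^n\times\R$. Then $f$ is admissible and $|f|=1$. So Lemma~\ref{jac}(a) applies everywhere, and $g$ does not depend on $y$.

The normalized linear homotopy from $u$ to $g$ has Lipschitz constant bounded by an absolute constant. By Stokes' theorem, the integrals of $u^*\sigma$ and $g^*\sigma$ over $B^n_\rho$ differ by at most $C(n)\rho^{n-1}$.

The cylinder $\Omega=B^n_\rho\times[-\rho/N,\rho/N]$ lies in $B_R$, where $R=\rho(1+N^{-2})^{1/2}$. Since $B_R\subset B^n_R\times[-R,R]$, we have $\Vol(B_R)\le2N\Vol(\Omega)$. By Lemma~\ref{jac}, the mean Jacobian of $g$ over $B^n_\rho$ is at most $8Ne^{-2\beta n}\le e^{-\beta n}$.
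\end{proof}

\subsection{A Fixed Dimension}

The next statement is essentially Gromov's flatness theorem. We derive it from the following result \cite[Theorem 1.1]{KMS}. \emph{A Lipschitz map between compact connected oriented Riemannian manifolds of the same dimension, possibly with boundary, whose differential is almost everywhere an orientation-preserving isometry, is a smooth isometric immersion.}

\begin{prop}\label{fixed}
For each $n\ge2$ we have $\mu_n(1)<1$ and $\sup_{L\ge2}D_n(L)/L^n<1$.
\end{prop}

\begin{proof}
By Stokes' theorem, $\int u^*\sigma$ is continuous under uniform convergence of $1$-Lipschitz maps. By the Arzel\`a--Ascoli theorem, the supremum defining $\mu_n(1)$ is attained. If it were $1$, the differential of an extremal map would be an orientation-preserving isometry almost everywhere. The flat ball would then be locally isometric to $S^n$, which is false for $n\ge2$.

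Now suppose that $L_i\ge2$ and $D_n(L_i)/L_i^n\to1$. By Claim~\ref{blowup} the $L_i$ are bounded. Passing to a limit gives, for some $L\ge2$, an $L$-Lipschitz map of degree $L^n$. This map is a local isometry from the sphere of radius $L$ to the unit sphere. That is impossible, since their curvatures differ.
\end{proof}

\subsection{The Lower Bound and the Choice of $\theta$}\label{sectlower}

For $L\le4$ the lower bound in Theorem~\ref{main} is given by the identity map. For $L>4$, choose a maximal family of disjoint open caps of radius $\pi/L$ in $S^n$. The concentric closed caps of radius $2\pi/L$ cover $S^n$. A cap of radius $r\le\pi/2$ occupies at most the fraction $\sin^nr$ of the sphere, so there are at least $(L/2\pi)^n$ caps.

Map each cap onto $S^n$, preserving orientation, by $(r,\xi)\mapsto(Lr,\xi)$ in polar coordinates. Send the rest of the sphere to the south pole. Since $\sin Lr\le L\sin r$ for $0\le r\le\pi/L$, this map is $L$-Lipschitz. Its degree is the number of caps.

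By Proposition~\ref{fixed} we can choose $\theta\in[e^{-\beta/j},1)$ such that $\theta^n$ exceeds both $\mu_n(1)$ and $\sup_{L\ge2}D_n(L)/L^n$ for $2\le n<n_0$. Theorem~\ref{main} now follows from Proposition~\ref{large}. Theorem~\ref{general} follows from Claim~\ref{blowup} and Proposition~\ref{flat}. It remains to prove Proposition~\ref{key}.

\section{Almost Stationary Random Points}\label{sectstat}

A subset of a large ball with relative volume $e^{-4\beta N}$ is very small. Nevertheless, we show that Lipschitz functions can hardly tell the uniform measure on it from its Gaussian convolutions. For a random vector $U$ in a Euclidean space, write $\Lt{U}=(\E\|U\|^2)^{1/2}$.

\begin{lem}\label{entropy}
Let $\beta>0$, $R\ge\beta^{-1/2}$ and $N\ge2$, and suppose that $\log(2\sqrt N)\le\beta N/2$. Let $X$ be uniformly distributed on a measurable set $S\subset B_R$ with $\Vol(S)\ge e^{-4\beta N}\Vol(B_R)$, and independent of $Z$. Then for every bounded $K$-Lipschitz map $u\colon\R^N\to V$ and every $0<r\le1$,
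$$\Bigl|\,\Lt{u(X+\sqrt r\,Z)}-\Lt{u(X)}\Bigr|\le3K\sqrt{\beta r}.$$
\end{lem}

\begin{proof}
Let $h$ denote differential entropy. By (G6),
$$h(X)=\log\Vol(S)\ge\frac N2\log\frac{2\pi eR^2}{N}-\log(2\sqrt N)-4\beta N.$$
Since $\E|X+\sqrt rZ|^2\le R^2+1$, formula (G5) gives
$$h(X+\sqrt rZ)-h(X)\le\frac{N}{2R^2}+\log(2\sqrt N)+4\beta N\le5\beta N.$$
Let $p_\tau$ be the density of $X+\sqrt\tau Z$, and let $\mathcal I(\tau)=\int|\nabla p_\tau|^2/p_\tau$. By (G7),
\begin{equation}\label{fisher}
\int_0^r\mathcal I(\tau)\,d\tau\le10\beta N^2.
\end{equation}

The function $\Phi(\tau)=\E\|u(X+\sqrt\tau Z)\|^2$ is continuous on $[0,r]$. For $\tau>0$, integration by parts and the Cauchy--Schwarz inequality give
$$|\Phi'(\tau)|=\frac1{2N}\Bigl|\int\bigl\langle\nabla\|u\|^2,\nabla p_\tau\bigr\rangle\Bigr|
\le\frac KN\int\|u\|\,|\nabla p_\tau|\le\frac KN\sqrt{\Phi(\tau)\,\mathcal I(\tau)}.$$
Here gradients of scalar functions carry the usual Euclidean norm. So for each $\eta>0$, the derivative of $\sqrt{\Phi+\eta}$ has absolute value at most $K\sqrt{\mathcal I}/(2N)$. Integrating, letting $\eta\to0$, and using \eqref{fisher}, we obtain
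$$\bigl|\sqrt{\Phi(r)}-\sqrt{\Phi(0)}\bigr|\le\frac K{2N}\sqrt{10\beta N^2r}\le3K\sqrt{\beta r}.\qedhere$$
\end{proof}

\section{A Korn Inequality at Three Scales}\label{sectkorn}

A smooth map $\R^N\to\R^N$ with orthogonal differential has zero Hessian. We need an approximate form of this fact with constants independent of $N$. It says that the Hessian is small if it is nearly constant and the differential is nearly orthogonal at two finer scales.

\begin{lem}\label{korn}
Let $f$ be admissible and let $0<t<s<T$. At every point of $\R^N$,
\begin{align*}
\|H_T\|^2\le{}&18\bigl(P_{T-t}\|H_t\|^2-\|H_T\|^2\bigr)\\
&+\frac92\cdot\frac{1-P_{T-t}\|A_t\|^2}{s-t}+\frac{1-P_{T-s}\|A_s\|^2}{T}.
\end{align*}
\end{lem}

We regard a Hessian $H$ as a family of vectors $H_{ij}=H_{ji}\in\R^N$. A matrix acts on $H$ by acting on each of these vectors. For a matrix $Q$ define
$$\Sigma(Q,H)_{ijk}=\langle H_{ij},Qe_k\rangle+\langle H_{ik},Qe_j\rangle.$$
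This expression is bilinear in $Q$ and $H$, and $\|\Sigma(Q,H)\|\le2\|H\|$ when $Q$ is a contraction.

\begin{claim}\label{algebra}
Fix $x\in\R^N$ and put $H=H_T(x)$. For every contraction $Q$,
$$\|H\|^2\le\frac94\|\Sigma(Q,H)\|^2+\frac{1-\|Q\|^2}{T}.$$
\end{claim}

\begin{proof}
Write $\Sigma=\Sigma(Q,H)$. The symmetry of $H$ gives
$$2\langle H_{ij},Qe_k\rangle=\Sigma_{ijk}+\Sigma_{jik}-\Sigma_{kij}.$$
Hence $\|Q^{\top}H\|\le\frac32\|\Sigma\|$.

Let $C=(I-QQ^{\top})^{1/2}$, so that $\|H\|^2=\|Q^{\top}H\|^2+\|CH\|^2$. Because $Q$ is a square matrix, $\|C\|^2=1-\|Q\|^2$. This is where the dimension of the target enters; compare Remark~\ref{examples}.

The matrix $C$ is constant, so $CH=\nabla P_T(C\nabla f)(x)$. Since $\nabla f$ is a contraction almost everywhere, $\|C\nabla f\|\le\|C\|$. Now (G2) gives $T\|CH\|^2\le1-\|Q\|^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{korn}]
Fix $x$ and put $H=H_T(x)$. Consider the matrix-valued function $G=I-A_t^{\top}A_t$. Since $0\le G\le I$,
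$$\|G\|^2\le\frac{\tr G}{N}=1-\|A_t\|^2.$$
The product rule gives $\partial_iG_{jk}=-\Sigma(A_t,H_t)_{ijk}$. Using $A_s=P_{s-t}A_t$ and the fact that $H$ is constant, we find
$$\Sigma(A_s,H)=P_{s-t}\Sigma(A_t,H)=-\nabla P_{s-t}G+P_{s-t}\Sigma(A_t,H-H_t).$$
Apply (G2) to the first term on the right and Jensen's inequality to the second. This gives, everywhere on $\R^N$,
$$\|\Sigma(A_s,H)\|^2\le\frac{2\,(1-P_{s-t}\|A_t\|^2)}{s-t}+8\,P_{s-t}\|H_t-H\|^2.$$
For each $y\in\R^N$, Claim~\ref{algebra} with $Q=A_s(y)$ now yields
$$\|H\|^2\le18\,P_{s-t}\|H_t-H\|^2(y)+\frac92\cdot\frac{1-P_{s-t}\|A_t\|^2(y)}{s-t}+\frac{1-\|A_s(y)\|^2}{T}.$$
Average over $y=x+\sqrt{T-s}\,Z$. Since $H=P_{T-t}H_t(x)$, we have
$$P_{T-t}\|H_t-H\|^2(x)=P_{T-t}\|H_t\|^2(x)-\|H\|^2,$$
and the lemma follows.
\end{proof}

\section{The Proof of Proposition~\ref{key}}\label{sectkey}

Suppose the proposition is false. Then for each integer $m\ge4$ it fails for $\beta=2^{-m}$ in arbitrarily large dimensions. So for each $m$ we can choose $N\ge2$ with $\log(2\sqrt N)\le\beta N/2$, an admissible $f\colon\R^N\to\R^N$, and $R\ge\beta^{-1/2}$, such that
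$$\Vol\bigl(E_\beta(f)\cap B_R\bigr)>e^{-4\beta N}\Vol(B_R).$$
Let $X$ be uniformly distributed on $E_\beta(f)\cap B_R$. All of $\beta,N,f,R,X$ depend on $m$.

By a \emph{scale} we mean one of the numbers $2,1,\frac12,\frac14,\dots$. For each scale $t\ge\beta$ put
$$a_m(t)=\Lt{A_t(X)},\qquad b_m(t)=\Lt{H_t(X)}.$$
By Lemma~\ref{entropy} and \eqref{lip}, for $0<r\le1$,
\begin{align}
\Bigl|\,\Lt{A_t(X+\sqrt rZ)}-a_m(t)\Bigr|&\le3\sqrt{\beta r/t},\label{statA}\\
\Bigl|\,\Lt{H_t(X+\sqrt rZ)}-b_m(t)\Bigr|&\le6\sqrt{\beta r}/t.\label{statH}
\end{align}

\subsection{Estimates at All Scales}

The definition of $E_\beta(f)$ bounds the Hessian at the smallest scale. The errors in \eqref{statH} with $r=t$ form a geometric series, so this bound persists at all larger scales.

\begin{claim}\label{scales}
For every scale $t$ with $\beta\le t\le1$:
\begin{enumerate}
\item[(i)] $b_m(2t)\le b_m(t)+6\sqrt{\beta/t}\le24$;
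\item[(ii)] $a_m(2t)^2\ge a_m(t)^2-6\sqrt\beta-t\bigl(b_m(t)+6\sqrt{\beta/t}\bigr)^2$;
\item[(iii)] $1-a_m(t)^2\le9\beta+6m\sqrt\beta+576\,t$.
\end{enumerate}
Moreover, $a_m(2)^2\le1/2$.
\end{claim}

\begin{proof}
Since $H_{2t}=P_tH_t$, Jensen's inequality and \eqref{statH} give
\begin{equation}\label{step}
b_m(2t)\le\Lt{H_t(X+\sqrt tZ)}\le b_m(t)+6\sqrt{\beta/t}.
\end{equation}
Applying (G2) to $\nabla f$ shows that $\beta\|H_\beta\|^2\le1-\|A_\beta\|^2$, and this is at most $9\beta$ on $E_\beta(f)$. So $b_m(\beta)\le3$. By induction, the right side of \eqref{step} is at most
$$3+6\sum_{i\ge0}2^{-i/2}<24.$$
This proves (i).

By (G3), $\|A_{2t}\|^2\ge P_t\|A_t\|^2-tP_t\|H_t\|^2$. Evaluate at $X$ and take expectations. The two norms compared in \eqref{statA} are at most $1$, so for $r=t$ their squares differ by at most $6\sqrt\beta$. Together with \eqref{step}, this proves (ii).

We have $a_m(\beta)^2\ge1-9\beta$. There are at most $m$ scales in $[\beta,t)$, and their sum is less than $t$. Summing (ii) over these scales and using (i) gives (iii).

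Finally, (G2) applied to $f$ gives $2\|A_2\|^2\le P_2|f|^2\le1$.
\end{proof}

\subsection{Passage to the Limit}

Pass to a subsequence of the integers $m$ along which $a_m(t)\to a(t)$ and $b_m(t)\to b(t)$ for every scale $t$. By Claim~\ref{scales}, for all scales $t\le1$,
\begin{gather}
b(2t)\le b(t)\le24,\qquad 1-a(t)^2\le576\,t,\label{lim1}\\
a(2t)^2\ge a(t)^2-t\,b(t)^2,\qquad a(2)^2\le1/2.\label{lim2}
\end{gather}
In particular, $b(t)$ increases to a finite limit $b_0$ as $t\to0$.

\begin{claim}
$b_0=0$.
\end{claim}

\begin{proof}
Fix scales $t<s<T\le1$. Evaluate Lemma~\ref{korn} at $X$, take expectations, and let $m\to\infty$. At fixed scales the errors in \eqref{statA} and \eqref{statH} tend to $0$. Using \eqref{lim1} we get
$$b(T)^2\le18\bigl(b(t)^2-b(T)^2\bigr)+\frac92\cdot\frac{576\,t}{s-t}+\frac{576\,s}{T}.$$
Let $t\to0$, and then $s\to0$. The result is $b(T)^2\le18\bigl(b_0^2-b(T)^2\bigr)$. Letting $T\to0$ gives $b_0^2\le0$.
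\end{proof}

Thus $b(t)=0$ at every scale. By \eqref{lim1} and \eqref{lim2},
$$\tfrac12\ge a(2)^2\ge a(t)^2\ge1-576\,t$$
for all scales $t\le1$. This is false for small $t$. The contradiction proves Proposition~\ref{key}, and with it Theorems~\ref{main} and~\ref{general}. \qed

\section{Gaussian Formulas}\label{sectgauss}

We record the standard facts used above, in our normalization. References are \cite{BGL} for (G1)--(G3) and \cite{CT} for (G5) and (G7). Below, $u\colon\R^N\to V$ is bounded and measurable, and $t>0$.

\medskip\noindent
(G1) The map $P_tu$ is smooth, with bounded derivatives. We have $P_sP_t=P_{s+t}$ and $\|P_tu\|^2\le P_t\|u\|^2$. If $u$ is Lipschitz, then $\nabla P_tu=P_t\nabla u$.

\medskip\noindent
(G2) $t\,\|\nabla P_tu\|^2\le P_t\|u\|^2-\|P_tu\|^2$.

\smallskip
Indeed, $\sqrt{t/N}\,\partial_iP_tu(x)=\E[\sqrt NZ_i\,u(x+\sqrt tZ)]$. The functions $1,\sqrt NZ_1,\dots,\sqrt NZ_N$ are orthonormal, so (G2) is Bessel's inequality.

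\medskip\noindent
(G3) If $u$ is Lipschitz, then $P_t\|u\|^2-\|P_tu\|^2\le t\,P_t\|\nabla u\|^2$.

\smallskip
This is the Gaussian Poincar\'e inequality, summed over the coordinates of $u$.

\medskip\noindent
(G4) If $u$ is $K$-Lipschitz, then $\nabla P_tu$ is $(K/\sqrt t)$-Lipschitz.

\smallskip
Apply (G2) to $u(\cdot+v)-u$, which is bounded by $K|v|$.

\medskip\noindent
(G5) For a random vector $Y$ in $\R^N$ with density $p$ and finite second moment, the entropy $h(Y)=-\int p\log p$ satisfies
$$h(Y)\le\frac N2\log\frac{2\pi e\,\E|Y|^2}{N}.$$

\medskip\noindent
(G6) For $N\ge2$ we have $\omega_N\ge(2\pi e/N)^{N/2}/(2\sqrt N)$.

\smallskip
This follows from $\omega_N=\pi^{N/2}/\Gamma(N/2+1)$ and Stirling's bound $\Gamma(x+1)\le\sqrt{2\pi x}\,(x/e)^xe^{1/(12x)}$.

\medskip\noindent
(G7) Let $X$ be a bounded random vector with a bounded density, independent of $Z$. Let $p_t$ be the density of $X+\sqrt tZ$. Then $\partial_tp_t=\Delta p_t/(2N)$ and $h(X+\sqrt tZ)\ge h(X)$, and de Bruijn's identity holds:
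$$\frac{d}{dt}\,h(X+\sqrt tZ)=\frac1{2N}\int\frac{|\nabla p_t|^2}{p_t}.$$

\end{document}
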